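\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}
\newcommand{\G}{\Gamma}\newcommand{\fh}{\mathcal H}
\newcommand{\fg}{\mathfrak g}\newcommand{\fk}{\mathfrak k}
\newcommand{\fp}{\mathfrak p}\newcommand{\fq}{\mathfrak q}
\newcommand{\fa}{\mathfrak a}\newcommand{\fb}{\mathfrak b}
\newcommand{\fl}{\mathfrak l}\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}\newcommand{\sH}{\mathsf H}
\newcommand{\bs}{\backslash}\newcommand{\e}{\varepsilon}
\newcommand{\la}{\langle}\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Ind}{Ind}\DeclareMathOperator{\Ad}{Ad}
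\DeclareMathOperator{\ad}{ad}\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\rk}{rank}

\begin{document}

\title[Property $F\otimes H$ for all lattices]{Property $F\otimes H$ and
optimal vanishing for non-uniform lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A group has property $F\otimes H$ if its first cohomology vanishes with
coefficients in every tensor product of a finite dimensional representation and
a unitary one. Fisher and Hitchman showed that this is equivalent to property
$(T)$ for cocompact lattices in semisimple Lie groups. We prove the equivalence
for all lattices, and for ambient groups with arbitrary center.

We deduce this from a vanishing theorem which holds, for every lattice, in all
degrees below the Vogan--Zuckerman bound. That bound is optimal for every
lattice. The theorem is new even for unitary coefficients, where the known range
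for non-uniform lattices of higher rank stops at the rank. The proof compares
$L^2$-cohomology with ordinary cohomology through a family of weighted
Laplacians. These are controlled in the cusps by Kempf's theory of unstable
vectors.
\end{abstract}
\maketitle

\section{Introduction and Statements of Results}

By the theorem of Delorme and Guichardet, Kazhdan's property $(T)$ amounts to the
vanishing of first cohomology for all unitary coefficients. In \cite{FH}, Fisher
and Hitchman proposed a larger class of coefficients. Cohomology always means
continuous cohomology.

\begin{defn}
A topological group $\Lambda$ has \emph{property $F\otimes H$} if
$H^1(\Lambda,F\otimes\fh)=0$ for every continuous finite dimensional
representation $F$ and every unitary representation $\fh$ of $\Lambda$.
\end{defn}

We take coefficients to be complex and Hilbert spaces to be separable, which
loses nothing \cite[\S3.2]{FH}. Our first result is the following.

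\begin{thm}\label{thm:FH}
Let $\Lambda$ be a connected semisimple Lie group with arbitrary center, or any
lattice in such a group. Then $\Lambda$ has property $F\otimes H$ if and only if
it has property $(T)$.
\end{thm}

\noindent{\bf On Theorem \ref{thm:FH}:}
\begin{enumerate}
\item The main theorem of \cite{FH} treats algebraic semisimple groups and their
cocompact lattices. That paper leaves open the non-uniform lattices, such as
$SL(3,\Z)$, and the infinite central extensions, such as the universal cover of
$Sp(4,\R)$. Both cases are settled here.
\item For $\fh=\C$ the vanishing goes back to Raghunathan and Margulis
\cite{Ra67,Ma}. Strong property $(T)$ for higher rank lattices \cite{dlS} does
not cover the general case. It allows only a small rate of exponential growth,
and the growth rate of $F$ is arbitrary.
\end{enumerate}

From now on $G$ is a non-trivial connected semisimple Lie group with finite
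center and no compact factors. We fix a Cartan involution $\theta$, with
$\fg=\fk\oplus\fp$, maximal compact subgroup $K$ and symmetric space $X=G/K$.

\begin{defn}
Let $F$ be an irreducible finite dimensional representation of $G$. Let $\cQ(F)$
be the set of parabolic subalgebras $\fq\subset\fg_\C$ which stabilize a line in
$F$, and put $c(\fq)=\dim\fp_\C/(\fp_\C\cap\fq)$. Define
\begin{align*}
r(G,F)&=\min\{c(\fq):\fq\in\cQ(F),\ \fq\ne\fg_\C\},\\
R(G,F)&=\min\{c(\fq):\fq\in\cQ(F),\ \fq\text{ contains no simple factor of }\fg\}.
\end{align*}
We write $r(G)=r(G,\C)$.
\end{defn}

Thus $R(G,F)\ge r(G,F)\ge r(G)\ge1$. The minimum defining $r(G,F)$ is attained at
a $\theta$-stable $\fq$ (Lemma \ref{lem:stable}), so $r(G)$ is the number
tabulated by Vogan and Zuckerman \cite{VZ}; see also \cite[Appendix A]{BS}. For
simple $G$ it is at least the real rank, and it equals $1$ only for
$\mathfrak{so}(n,1)$ and $\mathfrak{su}(n,1)$. In general it is the minimum over
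the simple factors. In particular
\begin{equation}\label{eq:T}
r(G)\ge2\quad\text{if and only if $G$ has property $(T)$.}
\end{equation}

\begin{thm}\label{thm:van}
Let $\G$ be any lattice in $G$ and $F$ an irreducible finite dimensional
representation of $G$.
\begin{enumerate}
\item For every unitary representation $\fh$ of $\G$ and every $k<r(G,F)$,
\[
H^k(\G,F\otimes\fh)\cong
\begin{cases}0&\text{if $F$ is non-trivial,}\\
H^k(G,\C)\otimes\fh^\G&\text{if $F$ is trivial.}\end{cases}
\]
\item Suppose $F\circ\theta\cong F$, as holds when $F$ is trivial. Then $\G$ has
a unitary representation $\fh$ with $\fh^\G=0$ and
$H^{r(G,F)}(\G,F\otimes\fh)\ne0$.
\end{enumerate}
\end{thm}

\noindent{\bf On Theorem \ref{thm:van}:}
\begin{enumerate}
\item The substance of the theorem is the non-uniform case. For cocompact
lattices it follows from \cite{VZ} by a known limiting argument, and results of
this type are in \cite{FH,BS}.
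\item For $F=\C$ it says that every lattice has the property $(T_{r(G)-1})$ of
Bader and Sauer, and that none has $(T_{r(G)})$. They proved vanishing for
irreducible lattices in degrees below $\min\{r(G),\rk_\R G\}$
\cite[Theorem B]{BS}. The extension to $L^p$ coefficients in \cite{BBBS} also
stops at the rank. In rank one, L\'opez Neumann and Paucar \cite{LP} went
further, and in particular settled $F_4^{-20}$.
\item The gain can be large. For $Sp(p,q)$ with $p\ge q\ge2$ the rank is $q$ and
$r(G)=2q$. For split $E_8$ the two numbers are $8$ and $29$, and for $E_8^{-24}$
they are $4$ and $24$. For split $G_2$ they are $2$ and $3$. So all lattices in
split $G_2$ have vanishing $H^2$ for all unitary coefficients, and are therefore
Frobenius stable by \cite{DGLT}.
\item For $\fh=\C$ and congruence subgroups, the range $k<r(G)$ is due to Li and
Sun \cite{LSun}. If $F$ has regular highest weight, then
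$r(G,F)=\frac12(\dim X-\rk\fg_\C+\rk\fk_\C)$. For $\fh=\C$ and arithmetic groups
this range is due to Li and Schwermer \cite{LSch} and to Saper \cite{Sa}.
\end{enumerate}

Theorem \ref{thm:van} rests on a Shapiro lemma for unitary induction. Let
$I(\fh)$ be the representation of $G$ unitarily induced from $\fh$.

\begin{thm}\label{thm:shapiro}
Let $\G$, $F$ and $\fh$ be as in Theorem \ref{thm:van}(1). Put $m=R(G,F)$ if $\G$
is irreducible and $m=r(G,F)$ otherwise. Then the natural map
\[
H^k(G,F\otimes I(\fh))\longrightarrow H^k(\G,F\otimes\fh)
\]
is bijective for $k<m$ and injective for $k=m$.
\end{thm}

Note that $R(G,F)\ge\rk_\R G$, and that property $(T)$ is not assumed. Induction
results below the rank, for $F$ trivial, are obtained in \cite{BS} from
polynomial filling inequalities. We use no filling inequalities. Instead we pass
from square integrable forms to all forms by allowing more and more growth in the
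cusps, a strategy familiar from Borel \cite{Bo74} and Franke \cite{Fr}. The
cohomology does not change along the way if certain weighted Laplacians are
bounded below near infinity.

Near infinity one meets representations induced from a unitary representation $W$
of a parabolic subgroup, twisted by a dominant character. For $\fh=\C$, the theory
of constant terms reduces matters to the case where the unipotent radical acts
trivially on $W$. This reduction is not available for general $\fh$, because the
spectrum of a unipotent subgroup can accumulate at the trivial character. The main
new step, Proposition \ref{prop:reduce}, replaces it. If the unipotent radical
acts non-trivially, then Kempf's optimal parabolic subgroup for a point of its
spectrum lets us shorten the twisting character without losing cohomology.

Sections \ref{sec:central} and \ref{sec:reduction} deduce Theorem \ref{thm:FH}
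from Theorem \ref{thm:van}. Section \ref{sec:comparison} reduces Theorem
\ref{thm:shapiro} to an estimate, which is proved in \S\ref{sec:estimate}. Theorem
\ref{thm:van} is proved in \S\ref{sec:sharp}.

\section{Central extensions and property $F\otimes H$}\label{sec:central}

We use three elementary facts. By induction on the length of $F$, it suffices to
test property $F\otimes H$ on irreducible $F$. The property passes to quotients.
Finally, restriction of $H^1$ to a subgroup of finite index, or to a cocompact
lattice, is injective. To see this, average the orbit of a point fixed by the
subgroup in the associated affine action.

\begin{lem}\label{lem:closed}
Let $F$ be a finite dimensional irreducible representation of $\Lambda$ which is
not unitarizable, and let $\fh$ be unitary. There are a finite set
$S\subset\Lambda$ and a constant $C$ with $\|v\|\le C\max_{s\in S}\|sv-v\|$ for
all $v\in F\otimes\fh$.
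\end{lem}

\begin{proof}
Regard $v$ as a map $F^*\to\fh$ and pull back the inner product. This gives a
positive semidefinite Hermitian form on $F^*$ of trace $\|v\|^2$, which depends
equivariantly on $v$. If the lemma fails, a limit of such forms is invariant and
non-zero. By irreducibility it is definite, so $F$ is unitarizable.
\end{proof}

\begin{prop}\label{prop:central}
Let $\Lambda$ be a discrete group with property $(T)$, and $N$ a normal subgroup
which is finite or central. If all finite index subgroups of $\Lambda/N$ have
property $F\otimes H$, then so do all finite index subgroups of $\Lambda$.
\end{prop}

\begin{proof}
The hypotheses pass to finite index subgroups, so we treat $\Lambda$ itself. Let
$F$ be irreducible. The image of $N$ in $GL(F)$ is finite. Indeed a central $N$
acts by scalars, and $\det F$ has finite order by property $(T)$. By Selberg's
lemma, some finite index subgroup of $\Lambda$ has torsion-free image in $GL(F)$.
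Passing to this subgroup and to an irreducible constituent of $F$, we may assume
that $N$ acts trivially on $F$. By property $(T)$ we may also assume that $F$ is
not unitarizable.

If $N$ is finite, then
$H^1(\Lambda,F\otimes\fh)=H^1(\Lambda/N,F\otimes\fh^N)=0$. Let $N$ be central and
let $b$ be a cocycle. Then
\begin{equation}\label{eq:central}
(z-1)b(g)=(g-1)b(z)\qquad(z\in N,\ g\in\Lambda).
\end{equation}
Let $v_n$ be the averages of $b$ over a F{\o}lner sequence of $N$, and let $\Pi$ be
the projection onto $F\otimes\fh^N$. By the mean ergodic theorem,
$(g-1)v_n\to\Pi b(g)-b(g)$. By Lemma \ref{lem:closed} the $v_n$ converge, so we may
replace $b$ by $\Pi b$. Now \eqref{eq:central} shows that each $b(z)$ is invariant,
hence zero by Lemma \ref{lem:closed}. So $b$ comes from $\Lambda/N$, and is a
coboundary.
\end{proof}

\section{Reduction to the vanishing theorem}\label{sec:reduction}

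We need the superrigidity theorems of Margulis, Corlette and Gromov--Schoen
\cite{Ma,Co,GS}, in the form recorded in \cite[\S3.3]{FH}.

\begin{thm}\label{thm:super}
Let $G$ be algebraically simply connected with property $(T)$, and let $\G<G$ be a
lattice. Every finite dimensional representation of $\G$ has the form
$\gamma\mapsto\pi'(\gamma)\pi''(\gamma)$, where $\pi'$ is a continuous
representation of $G$, and $\pi''$ is a representation of $\G$ with bounded image
commuting with $\pi'(G)$.
\end{thm}

\begin{proof}[Proof that Theorem \ref{thm:van} implies Theorem \ref{thm:FH}]
Property $F\otimes H$ implies $(T)$ by the Delorme--Guichardet theorem. For the
converse, suppose first that $\G<G$ is as in Theorem \ref{thm:super}. An
irreducible representation of $\G$ is then $F_1\otimes F_2$, with $F_1$ an
irreducible representation of $G$ and $F_2$ unitary. Absorb $F_2$ into $\fh$. If
$F_1$ is trivial, then $H^1$ vanishes by property $(T)$. Otherwise it vanishes by
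Theorem \ref{thm:van}(1) and \eqref{eq:T}. Passing to quotients gives the result
for lattices in adjoint groups without compact factors.

Now let $\Lambda$ be a lattice with property $(T)$ in a connected semisimple group
$\widetilde G$. Let $C$ be the product of the compact factors of $\widetilde G$.
Then $\Lambda\cap C$ is finite, and the image of $\Lambda$ in $\widetilde G/C$ is a
lattice. By the Borel density theorem its further image in $\Ad(\widetilde G/C)$ is
a lattice \cite[Chapter V]{Ra}, and the kernel of this second map is central. Two
applications of Proposition \ref{prop:central} show that $\Lambda$ has property
$F\otimes H$.

Finally, suppose that $\widetilde G$ has property $(T)$. The preimage of a
cocompact lattice in $\Ad\widetilde G$, which exists by \cite{Bo63}, is a cocompact
lattice in $\widetilde G$. It has property $F\otimes H$, so $\widetilde G$ does
too.
\end{proof}

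\section{A comparison theorem for non-uniform lattices}\label{sec:comparison}

In this section we prove Theorem \ref{thm:shapiro}, assuming the estimate stated as
Theorem \ref{thm:estimate}. We write $\pi$ for the representation on $F$, and
$\la\,,\ra$ for the Killing form.

\subsection{Some cohomology isomorphisms}\label{sub:iso}

Give $F$ an inner product for which $\pi(\fk)$ is skew-Hermitian and $\pi(\fp)$ is
Hermitian. Let $Y_j$ be an orthonormal basis of $\fp$. For $Y\in\fp$, let $e(Y)$
and $i(Y)$ be exterior and interior multiplication on $\bigwedge\fp^*$. For a
unitary representation $V$ of $G$, form the Hilbert spaces
\[
C^k(V)=\big(\textstyle\bigwedge^k\fp^*\otimes F\otimes V\big)^K .
\]
The smooth vectors form a complex with differential
$d=\sum_je(Y_j)(\pi(Y_j)+V(Y_j))$, and this complex computes $H^*(G,F\otimes V)$
\cite[Chapter IX]{BW}.

Let $\delta$ be the formal adjoint of $d$, and put $D=d+\delta$. By Kuga's lemma
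\cite[Chapter II]{BW}, the Laplacian $D^2$ is a scalar minus the Casimir operator
of $V$. Therefore $D$ is essentially self-adjoint \cite{NS}, and
\begin{equation}\label{eq:garding}
\|D\omega\|^2=\sum_j\|V(Y_j)\omega\|^2+O(\|\omega\|^2),
\end{equation}
with a constant independent of $V$. The domain of $D$ consists of the once
differentiable cochains. The common domain of its powers consists of the smooth
ones.

Let $\Omega$ be the complex of smooth $\G$-equivariant $F\otimes\fh$-valued forms
on $X$. It computes $H^*(\G,F\otimes\fh)$ \cite[\S4.1]{FH}. To $\eta\in\Omega$ we
attach the function $g\mapsto\pi(g)^{-1}(g^*\eta)_o$ on $G$, where $o$ is the base
point. This defines a pointwise norm $|\eta|$ on $\G\bs X$. It also identifies the
square integrable forms with $C^*(I(\fh))$, and the exterior derivative with $d$.

Let $\Omega_0\subset\Omega$ consist of the $\eta$ for which $\eta$ and $d\eta$ are
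square integrable. Then
\[
H^*(\Omega_0)=H^*(G,F\otimes I(\fh)),
\]
as in \cite{Bo83}. Indeed, $e^{-D^2}$ maps $\Omega_0$ into the smooth cochains. It
is homotopic to the identity through $\delta D^{-2}(1-e^{-D^2})$, and this operator
preserves both complexes by elliptic regularity.

The map in Theorem \ref{thm:shapiro} is induced by $\Omega_0\subset\Omega$. If $\G$
is cocompact, the two complexes coincide, so we assume that it is not. We may
replace $\G$ by a normal subgroup of finite index, since taking invariants under a
finite group is exact.

\subsection{An exhaustion function}

For $y\in\fp$, let $P_y$ be the parabolic subgroup whose Lie algebra is the sum of
the eigenspaces of $\ad y$ with non-negative eigenvalue. Let $N_y$ be its unipotent
radical, and $\chi_y$ its positive character with differential $\la y,\cdot\ra$.
The formulas
\[
b_y(p\kappa)=\log\chi_y(p),\qquad y\cdot(p\kappa)=\Ad(\kappa^{-1})y
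\qquad(p\in P_y,\ \kappa\in K)
\]
define a function $b_y$ on $X$ and a right action of $G$ on $\fp$. Both are
continuous in $y$. The orbit of $y$ is its $K$-orbit, and is isomorphic to
$P_y\bs G$. For $|y|=1$ the function $-b_y$ is a Busemann function. We have
\begin{equation}\label{eq:cocycle}
b_y(hh')=b_y(h)+b_{y\cdot h}(h').
\end{equation}

\begin{prop}\label{prop:phi}
After passing to a normal subgroup of finite index in $\G$, there is a smooth
proper function $\varphi:\G\bs X\to[0,\infty)$, with bounded derivatives of each
positive order, whose gradient has the following properties. Define
$y:\G\bs G\to\fp$ by $\la y(g),Y\ra=(Y\varphi)(g)$. Then:
\begin{enumerate}
\item $y(gh)-y(g)\cdot h\to0$ as $g\to\infty$ in $\G\bs G$, uniformly for $h$ in
compact sets.
\item Every limit value of $y$ at infinity has norm one. If $\G$ is irreducible, it
has a non-zero component in every simple factor of $\fg$.
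\end{enumerate}
\end{prop}

\begin{proof}
We may assume that $G$ is adjoint. It suffices to find a proper Lipschitz function
$\varphi_0\ge0$ on $\G\bs X$ with the following property.
\begin{itemize}
\item[$(*)$] Every sequence $g_n\to\infty$ in $\G\bs G$ has a subsequence along
which $\varphi_0(g_nh)-\varphi_0(g_n)\to b_y(h)$, locally uniformly in $h$, for
some $y$ as in (2).
\end{itemize}
Given $\varphi_0$, put $\varphi(g)=\int\varphi_0(gh')f(h')\,dh'$, where $f$ is a
smooth compactly supported $K$-bi-invariant probability density. The integral
$\int b_yf$ depends only on the $K$-orbit of $y$. So \eqref{eq:cocycle} shows that
$\varphi$ satisfies $(*)$ with the same limits, now with convergence of
derivatives. Hence $y(g_nh)\to y\cdot h$, which gives (1) and (2).

Up to finite index, $\G$ is a product of irreducible lattices. Suppose we have
functions $\varphi_j\ge1$ for the factors, with $\varphi_j=1$ for the cocompact
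ones. Then $\varphi_0=(\sum\varphi_j^2)^{1/2}$ satisfies $(*)$, with
$y=\sum c_jy_j$ and $c_j=\lim\varphi_j(g_n)/\varphi_0(g_n)$. So let $\G$ be
irreducible. In rank one, the complement of a compact set in $\G\bs X$ is a finite
disjoint union of quotients of horoballs \cite{GR}. We take $\varphi_0$ to be the
depth in these horoballs, extended by zero.

In higher rank we may assume, by arithmeticity \cite{Ma}, that $\G$ is an
arithmetic subgroup of a $\Q$-simple group $\mathbf G$ with $\mathbf G(\R)^0=G$.
The function we use is a variant of the degree of instability in reduction theory;
compare \cite{Gr}. Let $\mathbf P$ be a minimal $\Q$-parabolic subgroup with
unipotent radical $\mathbf N$, and let $\mathbf S\subset\mathbf P$ be a maximal
$\Q$-split torus. We may assume that $\fa=\Lie\mathbf S(\R)$ lies in $\fp$. Let
$\fa^+$ be the closed positive chamber. There is a $1$-Lipschitz map
$\sH:X\to\fa$ with $b_\nu=\la\nu,\sH\ra$ for $\nu\in\fa^+$, namely the
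$\fa$-coordinate of the Langlands decomposition. We lift these functions to
$\mathbf G(\R)$.

By reduction theory \cite{Bo69} there are a finite set $E\subset\mathbf G(\Q)$ and
a Siegel set $\mathfrak S$ with $\mathbf G(\R)=\G E\mathfrak S$. The set
$\sH(\mathfrak S)$ lies within bounded distance of $\fa^+$, and $\sH$ is proper on
$\mathfrak S$. Define
\[
\varphi_0(g)=\sup\{b_\nu(\xi g):\ \xi\in E^{-1}\G,\ \nu\in\fa^+,\ |\nu|=1\}.
\]
We claim that there is a constant $C$ with the following property. If
$\gamma\in E^{-1}\G E$ lies in the Bruhat cell $\mathbf Pw\mathbf N$, then
\begin{equation}\label{eq:height}
b_\nu(\gamma x)\le\la w^{-1}\nu,\sH(x)\ra+C|\nu|
\qquad(x\in\mathfrak S,\ \nu\in\fa^+).
\end{equation}
By linearity it suffices to treat a suitable multiple $\nu$ of a fundamental
weight. Then there is a rational representation with a rational vector $v$,
spanning a $\mathbf P$-stable line of weight $\nu$, such that
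$e^{-b_\nu(g)}=|g^{-1}v|$. Here the norm is $K$-invariant and the weight spaces are
orthogonal. The vectors $\gamma^{-1}v$ lie in a fixed lattice. Each has a non-zero
component of weight $w^{-1}\nu$, and its other components have higher weight. So
the component of weight $w^{-1}\nu$ has norm bounded below, and it is unchanged by
$\mathbf N(\R)$. Write $x\in\mathfrak S$ as $u\,z\exp(\sH(x))\,\kappa$, with
$u\in\mathbf N(\R)$, with $z$ in a compact subset of the centralizer of
$\mathbf S$, and with $\kappa$ in the maximal compact subgroup. We get
$|x^{-1}\gamma^{-1}v|\ge e^{-\la w^{-1}\nu,\sH(x)\ra-C}$, which proves the claim.

For each $g$ we can choose $\xi\in E^{-1}\G$ with $x=\xi g\in\mathfrak S$. By
\eqref{eq:height}, $\varphi_0(g)=|\sH(x)|+O(1)$. So $\varphi_0$ is finite,
$1$-Lipschitz and proper on $\G\bs X$. We add a constant at the end to make it
non-negative.

To check $(*)$, let $x_n=\xi_ng_n\in\mathfrak S$. Passing to a subsequence,
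$\sH(x_n)/|\sH(x_n)|\to\nu\in\fa^+$ and $\nu\cdot x_n\to y$. Let $h$ range over a
compact set containing the identity. The supremum defining $\varphi_0(g_nh)$ is
over terms $b_{\nu'}(\gamma x_nh)$ with $\gamma\in E^{-1}\G\xi_n^{-1}$. Only the
terms with $b_{\nu'}(\gamma x_n)\ge\varphi_0(g_n)-O(1)$ matter. For these,
\eqref{eq:height} gives
\[
\la w^{-1}\nu',\sH(x_n)\ra\ge|\sH(x_n)|-O(1),
\]
so $|\nu'-w\nu|\to0$ uniformly. Now $\nu$ is the only point of its Weyl orbit in
$\fa^+$. Hence for large $n$ we have $w\nu=\nu$, so that $\gamma\in P_\nu$ and
$\nu'\to\nu$. Uniformly over these terms, therefore,
\[
b_{\nu'}(\gamma x_nh)-b_{\nu'}(\gamma x_n)
=b_\nu(x_nh)-b_\nu(x_n)+o(1)=b_y(h)+o(1).
\]
Taking suprema gives the convergence in $(*)$. Finally, $P_\nu$ is a proper
$\Q$-parabolic subgroup of a $\Q$-simple group, so it contains no simple real
factor. Thus $\nu$ and $y$ have non-zero components in all of them.
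\end{proof}

For $s\ge0$, let $\Omega_s\subset\Omega$ consist of the $\eta$ for which
$e^{-s\varphi}\eta$ and $e^{-s\varphi}d\eta$ are square integrable. Put
$\Omega_\infty=\bigcup_s\Omega_s$. The next lemma is a version of Borel's theorem
on forms of moderate growth.

\begin{lem}\label{lem:moderate}
The inclusion $\Omega_\infty\subset\Omega$ is a homotopy equivalence.
\end{lem}

\begin{proof}
Choose $T$ with $|\nabla\varphi|\ge\frac12$ on $\{\varphi\ge T\}$. Let $\vartheta$
be a smooth cutoff which is $0$ below $T$ and $1$ above $T+1$. Let $\Phi_t$ be the
flow on $X$ of the vector field
$-\vartheta(\varphi)\nabla\varphi/|\nabla\varphi|^2$. This field is
$\G$-invariant and bounded, with bounded derivative. So $\Phi_t$ distorts lengths,
volumes and the norm on the coefficients by factors at most $e^{C|t|}$.

The map $\Psi(x)=\Phi_{\varphi(x)}(x)$ sends $X$ into $\{\varphi\le T+1\}$, which is
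compact modulo $\G$. Hence $|\Psi^*\eta|=O(e^{C\varphi})$ for every
$\eta\in\Omega$, and $\Psi^*$ maps $\Omega$ into $\Omega_\infty$. The homotopy
$\Phi_{u\varphi(x)}(x)$, $0\le u\le1$, gives an operator $h$ with
$1-\Psi^*=dh+hd$ and
\[
|h\eta|(x)\le Ce^{C\varphi(x)}\int_0^{\varphi(x)}|\eta|(\Phi_tx)\,dt .
\]
Put $f=e^{-s\varphi}|\eta|$. As $\varphi$ does not increase along the flow,
\[
e^{-(s+3C)\varphi}|h\eta|\le C\int_0^\infty e^{-2Ct}f\circ\Phi_t\,dt .
\]
The right side is square integrable when $f$ is, because
$\|f\circ\Phi_t\|\le e^{Ct}\|f\|$. So $h$ preserves $\Omega_\infty$.
\end{proof}

\subsection{A sufficient condition for the comparison}

On $C^*(I(\fh))$ consider the operators
\[
d_s=e^{-s\varphi}de^{s\varphi}=d+se(y),\qquad
\delta_s=\delta+si(y),\qquad D_s=d_s+\delta_s .
\]
Since $y$ is bounded, $D_s$ is self-adjoint on the domain of $D$. The estimate we
need is the following.

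\begin{thm}\label{thm:estimate}
Let $k<m$ and $s\ge0$. There are a compact set $B\subset\G\bs X$ and a constant
$c>0$ such that $\|D_s\omega\|\ge c\|\omega\|$ for every $k$-form $\omega$ in the
domain of $D$ which vanishes on $B$.
\end{thm}

\begin{proof}[Proof that Theorem \ref{thm:estimate} implies Theorem
\ref{thm:shapiro}]
By Lemma \ref{lem:moderate} and the long exact sequence, it suffices to show that
$\Omega_\infty/\Omega_0$ is exact in each degree $k<m$. We show that each $s\ge0$
has an $\e>0$ such that $\Omega_{s+\tau_2}/\Omega_{s+\tau_1}$ is exact in degree
$k$ whenever $\max(-s,-\e)\le\tau_1<\tau_2\le\e$. Compactness of intervals then
gives exactness of every $\Omega_S/\Omega_0$, and so of their union. The method is
the conjugation argument of Combes and Thomas \cite{CT}.

Apply Theorem \ref{thm:estimate} to the product of $\omega$ and a cutoff which
vanishes on $B$ and equals $1$ near infinity. We find a real
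$\zeta\in C_c^\infty(\G\bs X)$ with
$\|\omega\|\le C(\|D_s\omega\|+\|\zeta\omega\|)$ for all $k$-forms in the domain of
$D$. So $A=D_s^2+\zeta^2$ is invertible on $k$-forms.

For $0\le j\le2$ let $\cS^j$ be the domain of $D^j$, and let $\cS^{-j}$ be its
dual. By \eqref{eq:garding}, smooth bundle endomorphisms with bounded derivatives
act boundedly on these spaces. In degree $k$, the map $A:\cS^{j+1}\to\cS^{j-1}$ is
an isomorphism for $j=1,0,-1$. Moreover
\[
e^{-\tau\varphi}Ae^{\tau\varphi}=\big(D_s+\tau(e(y)-i(y))\big)^2+\zeta^2
\]
is norm continuous in $\tau$ between the same spaces. Put
$\cS^j_\tau=e^{\tau\varphi}\cS^j$. Then there is $\e>0$ such that, in degree $k$,
\begin{equation}\label{eq:iso}
A:\cS^{j+1}_\tau\to\cS^{j-1}_\tau\ \text{ is bijective for $j=1,0,-1$ and
$|\tau|\le\e$.}
\end{equation}

Multiply the complexes by $e^{-s\varphi}$. A cocycle in the quotient is then a
smooth $k$-form $\eta\in\cS^0_{\tau_2}$ with $d_s\eta\in\cS^0_{\tau_1}$. Solve
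$Au=\eta$ with $u\in\cS^2_{\tau_2}$. By ellipticity $u$ is smooth. With
$v=\delta_sd_su$ we have
\[
\eta=d_s\delta_su+v+\zeta^2u,\qquad \delta_sv=0,\qquad
d_sv=d_s\eta-d_s(\zeta^2u)\in\cS^0_{\tau_1}.
\]
Hence $Av=\delta_sd_sv+\zeta^2v$ lies in $\cS^{-1}_{\tau_1}$. By \eqref{eq:iso},
$Av=Av'$ for some $v'\in\cS^1_{\tau_1}$. Also by \eqref{eq:iso}, $A$ is injective
on $\cS^0_{\tau_2}$, so $v=v'$. Thus $\eta-d_s(\delta_su)\in\cS^0_{\tau_1}$ with
$\delta_su\in\cS^1_{\tau_2}$. This says that $\eta$ is a coboundary in the
quotient.
\end{proof}

\section{The estimate on the Laplacian}\label{sec:estimate}

We introduce model operators which describe $D_s$ at infinity, and prove a
vanishing theorem for them. Theorem \ref{thm:estimate} is deduced in
\S\ref{sub:infinity}.

\subsection{Models}

A \emph{model} is a triple $(P,W,\nu)$, where $\nu\in\fp$, where $P\subset P_\nu$
is a parabolic subgroup of $G$, and where $W$ is a unitary representation of $P$.
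We allow $P=G$. Realize the unitarily induced representation $\Ind_P^GW$ on
$W$-valued functions on $K$, and let $y_\nu$ be the function
$\kappa\mapsto\nu\cdot\kappa$. On $C^*(\Ind_P^GW)$ define
\[
d_\nu=d+e(y_\nu),\qquad\delta_\nu=\delta+i(y_\nu),\qquad D_\nu=d_\nu+\delta_\nu .
\]
Then $D_\nu$ is self-adjoint on the domain of $D$. We call the elements of its
kernel \emph{harmonic}. The operator $d_\nu$ is the differential of the
$(\fg,K)$-complex of $F\otimes\Ind_P^G(W\otimes\chi_\nu)$. In particular
$d_\nu^2=0$.

\begin{thm}\label{thm:model}
Suppose that a model $(P,W,\nu)$ has a non-zero harmonic $k$-cochain. Then there is
$\fq\in\cQ(F)$ with $c(\fq)\le k$, such that every simple factor of $\fg$ contained
in $\fq$ is contained in $\Lie P$.
\end{thm}

We record some formal properties of models. If $P\subset P'\subset P_\nu$, then by
induction in stages $(P,W,\nu)$ and $(P',\Ind_P^{P'}W,\nu)$ have the same cochains
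and operators. Evaluation at the identity identifies the $k$-cochains isometrically
with $(\bigwedge^k\fp^*\otimes F\otimes W)^{K\cap P}$. Choose $X_j\in\Lie P$ with
$X_j-Y_j\in\fk$. In this picture
\begin{equation}\label{eq:dP}
d_\nu=\sum_je(Y_j)W(X_j)+a+e(\nu),
\end{equation}
where $a$ is an endomorphism of $\bigwedge\fp^*\otimes F$ independent of $W$ and
$\nu$. From \eqref{eq:garding} we get, for each $Z\in\Lie P$,
\begin{equation}\label{eq:gardingP}
\|W(Z)\omega\|\le C(\|D_\nu\omega\|+\|\omega\|),
\end{equation}
uniformly in $W$ and in bounded $\nu$.

The following limiting argument is due to Mok \cite{Mok}; see also \cite{BS}. We
fix a non-principal ultrafilter.

\begin{lem}\label{lem:limit}
Let $(P,W_n,\nu_n)$ be models with $\nu_n\to\nu$, and let $\omega_n$ be unit
$k$-cochains with $\|D_{\nu_n}\omega_n\|\to0$. Then the ultraproduct of the $W_n$
has a separable continuous subrepresentation $W$ for which $\omega=(\omega_n)$ is a
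harmonic unit cochain of $(P,W,\nu)$.
\end{lem}

\begin{proof}
Consider the bounded sequences on which $P$ acts equicontinuously. The closure of
their classes is a continuous unitary representation. By \eqref{eq:gardingP} it
contains the components of $\omega$. Let $W$ be the subrepresentation they
generate. Let $\eta=(\eta_n)$ be a cochain obtained from such sequences by
convolving with test functions on $P$ and averaging over $K\cap P$. By
\eqref{eq:dP}, $D_\nu\eta=(D_{\nu_n}\eta_n)$, so $(\omega,D_\nu\eta)=0$. These
$\eta$ form a core for the self-adjoint operator $D_\nu$. Hence $D_\nu\omega=0$.
\end{proof}

\subsection{Unstable vectors}

Let $L$ be the centralizer of $\nu\in\fp$ in a product of simple factors of $G$
whose Lie algebra contains $\nu$. Let $L$ act on a finite dimensional real vector
space $U$ through an algebraic representation of the complexification of $\Ad L$.
Assume that $\nu$ acts by a non-zero scalar, so that every vector is unstable. For
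$\beta\in\fl\cap\fp$ put $Q_\beta=L\cap P_\beta$. Let $U_\beta$ be the sum of the
eigenspaces of $\beta$ in $U$ with eigenvalue at least $|\beta|^2$. It is stable
under $Q_\beta$.

\begin{thm}[Kempf, Hesselink, Kirwan, Ness]\label{thm:kempf}
There are a finite set $\mathcal B\subset(\fl\cap\fp)\setminus\{0\}$ and, for
$\beta\in\mathcal B$, continuous non-zero functions
$\psi_\beta:U_\beta\to[0,\infty)$ with the following properties. Put
$U_\beta^{ss}=\{\psi_\beta>0\}$ and $S_\beta=L\cdot U^{ss}_\beta$.
\begin{enumerate}
\item $\psi_\beta$ is positively homogeneous of degree one, and
$\psi_\beta(q\xi)=\chi_\beta(q)\psi_\beta(\xi)$ for $q\in Q_\beta$.
\item $U\setminus\{0\}$ is the disjoint union of the $S_\beta$, and the map
$L\times_{Q_\beta}U_\beta^{ss}\to S_\beta$ is bijective.
\item $U_\beta\setminus U_\beta^{ss}\subset
\{0\}\cup\bigcup_{|\beta'|>|\beta|}S_{\beta'}$.
\end{enumerate}
\end{thm}

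This is the stratification of the null cone in \cite{Ke,He,Ne} and
\cite[\S12]{Ki}. One takes $\psi_\beta=\sum|f_i|^{1/\deg f_i}$, composed with the
projection to the $|\beta|^2$-eigenspace, where the $f_i$ are homogeneous
generators of the semi-invariants which define semistability on that eigenspace.
The real statement follows from the complex one, because the optimal parabolic
subgroup of a real vector is unique and hence defined over $\R$. A direct treatment
of the real stratification is given in \cite{BL}.

\subsection{Removing the action of the unipotent radical}

Fix $k$ and a set $\Sigma$ of simple factors of $G$. Call a model $(P,W,\nu)$
\emph{good} if it has a non-zero harmonic $k$-cochain and $P$ contains no factor in
$\Sigma$.

\begin{prop}\label{prop:reduce}
If there is a good model, then there is one in which $N_\nu$ acts trivially on $W$.
\end{prop}

\begin{proof}
\emph{Step 1: a minimal model.} There are finitely many $K$-conjugacy classes of
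parabolic subgroups. So by Lemma \ref{lem:limit} there is a good model for which
$|\nu|$ is least possible. If $\nu=0$ we are done.

Otherwise write $G=G'G''$, where $G'$ is the product of the simple factors in which
$\nu$ has a non-zero component, and $G''$ is the product of the others. By induction
in stages we may enlarge $P$ so that $P\cap G'=P_\nu\cap G'$, and the model stays
good. Then $P=LNP''$, where $L$ is the centralizer of $\nu$ in $G'$, $N=N_\nu$, and
$P''=P\cap G''$. We keep $P$ and $\nu$ fixed from now on.

Let $c_1>\dots>c_l>0$ be the positive eigenvalues of $\ad\nu$. Let $N_j$ be the
connected subgroup corresponding to the eigenvalues $\ge c_j$, and let $N_0=1$.
These subgroups are normal in $P$, and $N_l=N$. We show by induction on $j$ that
there is a good model $(P,W,\nu)$ with $W$ trivial on $N_j$.

Assume this for $j-1$. The quotient $N_j/N_{j-1}$ is a vector group centralized by
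$N$ and $P''$. Let $U$ be its dual. Then $P$ acts on $U$ through $L$, and $\nu$
acts by the scalar $-c_j$. A unitary representation $W$ of $P/N_{j-1}$ determines a
$P$-covariant spectral measure on $U$. Apply Theorem \ref{thm:kempf}, and let
$n(W)$ be the least $|\beta|$ for which this measure charges $S_\beta$. If there is
no such $\beta$, put $n(W)=\infty$. This happens exactly when $W$ is trivial on
$N_j$. Among the good models $(P,W,\nu)$ with $W$ trivial on $N_{j-1}$, choose one
with $n(W)$ maximal. We assume that $n(W)<\infty$ and derive a contradiction.

\emph{Step 2: an operator which twists by $\beta$.} The representation $W$ is the
direct sum of its parts carried by $\{0\}$ and by the strata. One of these parts is
good. By maximality we may assume that $W$ is carried by a single stratum
$S_\beta$, with $|\beta|=n(W)$.

Put $P_1=Q_\beta NP''$. By Theorem \ref{thm:kempf}(2) and Mackey's imprimitivity
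theorem, $W=\Ind_{P_1}^PW_1$, where $W_1$ is trivial on $N_{j-1}$ and its spectral
measure is carried by $U_\beta^{ss}$. So $(P_1,W_1,\nu)$ has a harmonic unit
$k$-cochain $\omega$.

Applying Theorem \ref{thm:kempf}(1) to $q=\exp\nu$ gives $\la\beta,\nu\ra=-c_j<0$.
Also $\beta$ commutes with $\nu$. Therefore, for all small $\e>0$,
\begin{equation}\label{eq:shorter}
P_1\subset P_{\nu+\e\beta}\qquad\text{and}\qquad|\nu+\e\beta|<|\nu| .
\end{equation}
We will show that $(P_1,W_1,\nu+\e\beta)$ is good, contrary to the minimality of
$|\nu|$.

Let $t$ be the self-adjoint operator on $W_1$ given by the function
$\log\psi_\beta$. Extend $\chi_\beta$ from $Q_\beta$ to a character $\chi$ of $P_1$
which is trivial on $NP''$. Its differential is $\la\beta,\cdot\ra$, and
$W_1(q)tW_1(q)^{-1}=t-\log\chi(q)$ for $q\in P_1$. Let $f$ be a bounded smooth real
function with bounded derivative. Then $f(t)$ preserves the once differentiable
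cochains, and \eqref{eq:dP} gives
\begin{equation}\label{eq:comm}
d_\nu f(t)=f(t)d_\nu-f'(t)e(\beta),\qquad
\delta_\nu f(t)=f(t)\delta_\nu+f'(t)i(\beta).
\end{equation}

\emph{Step 3: a gap for large $|t|$.} We claim that there are $T,c>0$ with
$\|D_\nu\eta\|\ge c\|\eta\|$ for every $k$-cochain $\eta$ in the domain whose
spectral support lies in $\{|t|\ge T\}$.

If not, there are unit cochains $\eta_n$, supported in $\{|t|\ge n\}$, with
$\|D_\nu\eta_n\|\to0$. Let $\mu_n$ be their spectral measures on $U_\beta$. By
\eqref{eq:gardingP} the second moments of the $\mu_n$ are bounded. So the $\mu_n$
are tight. Since $\psi_\beta(\xi)\le C|\xi|$, also $\mu_n\{t\ge n\}\to0$. Hence
every weak limit of the $\mu_n$ is carried by
$\{\psi_\beta=0\}=U_\beta\setminus U^{ss}_\beta$.

Lemma \ref{lem:limit} gives a harmonic unit cochain $\eta$ for a model
$(P_1,W_2,\nu)$ with $W_2$ trivial on $N_{j-1}$. Its matrix coefficients on $N_j$
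are limits of those of the $\eta_n$, so its spectral measure is a weak limit of the
$\mu_n$. We may therefore replace $W_2$ by its part carried by the $P_1$-invariant
set $U_\beta\setminus U^{ss}_\beta$. Then $(P,\Ind_{P_1}^PW_2,\nu)$ is good, and
$n(\Ind_{P_1}^PW_2)>|\beta|$ by Theorem \ref{thm:kempf}(3). This contradicts the
choice of $W$ and proves the claim.

\emph{Step 4: exponential decay.} We argue as in Agmon's estimates \cite{Ag}. Fix
$0<\e<c/|\beta|$ so small that \eqref{eq:shorter} holds. Let $\vartheta$ be a smooth
cutoff, equal to $0$ on $[-T,T]$ and to $1$ outside $[-T-1,T+1]$. Put
\[
f_n(x)=\frac{\vartheta(x)\cosh\e x}{1+n^{-1}\cosh\e x}.
\]
Then $|f_n'|\le\e f_n+C$, with $C$ independent of $n$. The operator
$i(\beta)-e(\beta)$ is $|\beta|$ times an isometry. By Step 3 and \eqref{eq:comm},
\[
c\|f_n(t)\omega\|\le\|D_\nu f_n(t)\omega\|=|\beta|\,\|f_n'(t)\omega\|
\le\e|\beta|\,\|f_n(t)\omega\|+C|\beta| .
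\]
So $\|f_n(t)\omega\|$ is bounded. By monotone convergence, both
$\omega_\pm=e^{\pm\e t}\omega$ have finite norm.

\emph{Step 5: the shorter model is good.} Put $\nu'=\nu+\e\beta$ and
$g_n(x)=e^{\e x}/(1+n^{-1}e^{\e x})$. By dominated convergence,
$g_n(t)\omega\to\omega_+$, and by \eqref{eq:comm},
\[
d_{\nu'}g_n(t)\omega=(\e g_n-g_n')(t)\,e(\beta)\omega\longrightarrow0 .
\]
So $\omega_+$ is orthogonal to the image of $\delta_{\nu'}$ on smooth cochains.
Using $g_n(-t)$ in the same way, $\omega_-$ is orthogonal to the image of $d_{\nu'}$.

Since $D_{\nu'}$ is essentially self-adjoint on smooth cochains, the closures of
these two images and the space $\ker D_{\nu'}$ form an orthogonal decomposition of
the cochains. But $(\omega_+,\omega_-)=\|\omega\|^2=1$. So $\omega_+$ has a non-zero
projection to $\ker D_{\nu'}$, and $(P_1,W_1,\nu')$ is good. This is the desired
contradiction.
\end{proof}

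\subsection{Models on which the unipotent radical acts trivially}

We use the following part of the classification in \cite{VZ}, with the unitarity
theorem of \cite{Vo}.

\begin{thm}[Vogan--Zuckerman]\label{thm:VZ}
Let $M$ be a connected reductive group with compact center and Cartan decomposition
$\fm=\fk_M\oplus\fp_M$. Let $E$ be an irreducible finite dimensional representation
of $M$.
\begin{enumerate}
\item Let $\sigma$ be irreducible unitary with $H^j(M,E\otimes\sigma)\ne0$. Then
there is a $\theta$-stable parabolic subalgebra $\fq_M\subset\fm_\C$ with
$c(\fq_M)\le j$ which acts on a line in $E$ by a $\theta$-invariant character. Any
non-compact simple factor contained in $\fq_M$ acts trivially in $\sigma$.
\item Conversely, suppose a $\theta$-stable parabolic subalgebra $\fq_M$ acts on a
line in $E$ by a $\theta$-invariant character. Then there is an irreducible unitary
$\sigma$ for which $H^*(M,E\otimes\sigma)$ is non-zero and begins in degree
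$c(\fq_M)$.
\end{enumerate}
\end{thm}

The computation below refines \cite[Theorem 1.4]{LSun}, which gives the bound
$r(G)$, by keeping track of $F$. Arguments of a similar kind appear in
\cite{LSch,Sa}.

\begin{proof}[Proof of Theorem \ref{thm:model}]
Let $\Sigma$ be the set of simple factors not contained in $P$. By Proposition
\ref{prop:reduce} we may pass to a good model $(P,W,\nu)$ with $W$ trivial on
$N_\nu$. We must find $\fq\in\cQ(F)$ with $c(\fq)\le k$ which contains no factor in
$\Sigma$.

Let $P_\nu=MAN$ be the Langlands decomposition, and put $\sigma=\Ind_P^{P_\nu}W$.
This is a unitary representation of $MA$. If a factor $G_i\in\Sigma$ lies in $M$,
then it has no invariant vector in $\sigma$. Indeed $\sigma|_{G_i}$ is induced from
a proper parabolic subgroup, and the corresponding flag manifold has no finite
invariant measure. Decomposing $\sigma$ as a direct integral, we may assume that it
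is irreducible, keeping this property and a non-zero harmonic $k$-cochain. That
cochain is closed and not exact, so
\[
H^k\big(\fg,K;F\otimes\Ind_{P_\nu}^G(\sigma\otimes\chi_\nu)\big)\ne0 .
\]

Let $\mathfrak h_M\subset\fb_M$ be a Cartan and a Borel subalgebra of $\fm_\C$. Use
the Cartan subalgebra $\mathfrak h_M+\fa_\C$ of $\fg_\C$, with positive roots those
of $\fb_M+\fn_\C$. Let $\lambda$ be the highest weight of $F$ and $\rho$ the half
sum of the positive roots. By \cite[Theorem III.3.3]{BW} there is a Weyl group
element $w$ such that $\mu=w(\lambda+\rho)$ is dominant for $\fb_M$ and
\[
\mu|_\fa=-\nu,\qquad
H^j(\fm,K\cap M;E\otimes\sigma)\ne0\ \text{ for some }j\le k-\ell(w).
\]
Here $E$ is the irreducible $\fm$-module of highest weight
$(\mu-\rho)|_{\mathfrak h_M}$, and $\ell(w)$ is the number of roots $\alpha$ of
$\fn_\C$ with $\la\mu,\alpha\ra<0$.

Apply Theorem \ref{thm:VZ}(1) to a suitable constituent of $\sigma|_{M^0}$. We
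obtain $\fq_M$, with $\theta$-stable Levi subalgebra $\fl_M$. Neither $E$ nor
$\ell(w)$ depends on the choice of $(\mathfrak h_M,\fb_M)$. So we may take this
pair $\theta$-stable, with $\mathfrak h_M\subset\fl_M$ and $\fb_M\subset\fq_M$. Then
$\mu|_{\mathfrak h_M}$ is $\theta$-invariant. Since $\theta=-1$ on $\fa$,
\begin{equation}\label{eq:theta}
\theta\mu=\mu+2\nu .
\end{equation}

Let $\fb\supset\fb_M$ be the Borel subalgebra of $\fg_\C$ whose roots are those with
$\la\mu,\alpha\ra>0$. For $\fb$, the highest weight of $F$ is $w\lambda$ and the
half sum of the positive roots is $w\rho$. Let $\alpha$ be a simple root of $\fl_M$.
As $\fq_M$ stabilizes the highest weight line of $E$,
\[
\la w\lambda,\alpha^\vee\ra+\la w\rho,\alpha^\vee\ra=\la\mu,\alpha^\vee\ra=1 .
\]
The first term is non-negative and the second is at least $1$. So $\alpha$ is simple
for $\fb$ and orthogonal to $w\lambda$. It follows that $\fq=\fb+\fl_M$ is a
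parabolic subalgebra in $\cQ(F)$ which contains $\fq_M$. Its Levi subalgebra is
$\fl_M+\fa_\C$. A simple factor of $\fg$ contained in $\fq$ therefore lies in
$\fq_M$, and by Theorem \ref{thm:VZ}(1) it is not in $\Sigma$.

It remains to bound $c(\fq)$. With root vectors $X_\alpha$, we have
\[
\fp_\C=(\fp_M)_\C\oplus\fa_\C\oplus
\bigoplus_{\alpha\text{ root of }\fn_\C}\C\,(X_\alpha-\theta X_\alpha).
\]
Let $\alpha$ be a root of $\fn_\C$ with $\la\mu,\alpha\ra>0$. By \eqref{eq:theta},
$\la\mu,\theta\alpha\ra=\la\mu,\alpha\ra+2\la\nu,\alpha\ra>0$. So
$X_\alpha-\theta X_\alpha\in\fq$. Since $\mu$ is regular, this leaves exactly
$\ell(w)$ roots of $\fn_\C$, and $c(\fq)\le c(\fq_M)+\ell(w)\le k$.
\end{proof}

\subsection{Passing to the limit in the cusps}\label{sub:infinity}

\begin{proof}[Proof of Theorem \ref{thm:estimate}]
Suppose the theorem fails. Then there are unit $k$-forms $\omega_n$, with supports
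leaving every compact set, such that $\|D_s\omega_n\|\to0$. Consider the bounded
sequences in $I(\fh)$ on which $G$ acts equicontinuously and whose supports leave
every compact set. Let $V$ be the closure of their classes in the ultrapower. By
\eqref{eq:garding}, $\omega=(\omega_n)$ is a unit vector in $C^k(V)$.

A continuous function $f$ on $\fp$ acts on $V$ as multiplication by $f\circ y$. This
defines a spectral measure on $\fp$, carried by the set of limit values of $y$ at
infinity. By Proposition \ref{prop:phi}(1), it is covariant for the right action of
$G$ on $\fp$. Write $y_\infty$ for the identity function of $\fp$, acting through
this measure. The proof of Lemma \ref{lem:limit} shows that $\omega$ lies in the
kernel of $D+s(e(y_\infty)+i(y_\infty))$.

Pass to the separable covariant system generated by the components of $\omega$, and
disintegrate it over the space of $G$-orbits in $\fp$, which is a closed Weyl
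chamber. We obtain a covariant system carried by the orbit $P_\nu\bs G$ of a single
limit value $\nu$, still with a non-zero $k$-cochain in the kernel. By the
imprimitivity theorem this system is $\Ind_{P_\nu}^GW$ for a unitary representation
$W$, with $y_\infty$ acting as $y_\nu$. Thus the model $(P_\nu,W,s\nu)$ has a
non-zero harmonic $k$-cochain.

By Proposition \ref{prop:phi}(2), $P_\nu\ne G$. If $\G$ is irreducible, then $P_\nu$
contains no simple factor. In either case Theorem \ref{thm:model} gives $k\ge m$, a
contradiction.
\end{proof}

This completes the proof of Theorem \ref{thm:shapiro}.

\section{Vanishing and sharpness}\label{sec:sharp}

\begin{lem}\label{lem:stable}
The minimum defining $r(G,F)$ is attained at a $\theta$-stable parabolic subalgebra.
\end{lem}

\begin{proof}
Fix the conjugacy class of a minimizer. For a Borel subalgebra $\fb$, let
$\fq(\fb)$ be the member of this class which contains $\fb$. The function
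$c(\fq(\fb))$ on the flag variety is lower semicontinuous and $K_\C$-invariant. So
it attains its minimum on a closed $K_\C$-orbit, and such an orbit consists of
$\theta$-stable Borel subalgebras \cite{Sp}. For such a $\fb$ put $\fq=\fq(\fb)$.
Then $\fq\cap\theta\fq$ contains $\fb$, so it is a proper $\theta$-stable member of
$\cQ(F)$. It has the same intersection with $\fp_\C$ as $\fq$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:van}]
(1) Let $k<r(G,F)$. By Theorem \ref{thm:shapiro} we must compute
$H^k(G,F\otimes I(\fh))$. We have $I(\fh)=\fh^\G\oplus V$ with $V^G=0$. The first
summand contributes $H^k(G,F)\otimes\fh^\G$, which is zero for non-trivial $F$
\cite[Chapter II]{BW}.

It remains to see that $H^k(G,F\otimes V)=0$. This is clear if $F$ is trivial and
$k=0$. In the other cases we show that $D$ is bounded below on $C^k(V)$. That
suffices, since a closed smooth cochain $\omega$ then equals $d\delta D^{-2}\omega$.

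If $D$ is not bounded below, Lemma \ref{lem:limit} with $P=G$ gives a non-zero
harmonic $k$-cochain for a subrepresentation $W$ of the ultrapower of $V$. If $F$ is
trivial and $k\ge1$, then $G$ has property $(T)$ by \eqref{eq:T}. So $V$ has a
spectral gap, and $W^G=0$. Decompose $W$ into irreducibles and apply Theorem
\ref{thm:VZ}(1). We find $\fq\in\cQ(F)$ with $c(\fq)\le k$. It is proper, because
either $F$ or the irreducible constituent is non-trivial. This contradicts
$k<r(G,F)$.

(2) Put $r=r(G,F)$, and let $\fq$ be as in Lemma \ref{lem:stable}. An isomorphism
$F\cong F\circ\theta$ preserves the unique $\fq$-stable line in $F$. So $\fq$ acts
on this line by a $\theta$-invariant character. By Theorem \ref{thm:VZ}(2) there is
an irreducible unitary representation $V$ of $G$ for which $H^*(G,F\otimes V)$
begins in degree $r\ge1$. In particular $V$ is non-trivial, and hence infinite
dimensional.

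Let $\fh=V|_\G$. If $v\in\fh^\G$ were non-zero, then
$\int_{G/\G}(\,\cdot\,,gv)\,gv\,dg$ would be a non-zero compact operator commuting
with $G$, which is impossible. So $\fh^\G=0$. Now $V$ is a direct summand of
$I(\fh)\cong V\otimes L^2(\G\bs G)$, so $H^r(G,F\otimes I(\fh))\ne0$. The map of
Theorem \ref{thm:shapiro} is injective in degree $r\le m$. Hence
$H^r(\G,F\otimes\fh)\ne0$.
\end{proof}

We close with the one case in which we do not claim optimality. Suppose that
$F\circ\theta\not\cong F$. Then Theorem \ref{thm:VZ}(1) and the argument above show
that $G$ and its cocompact lattices have no cohomology with coefficients
$F\otimes\fh$ in any degree. A non-uniform lattice can still have cohomology coming
from its cusps. Theorem \ref{thm:van}(1) shows that this begins no earlier than
degree $r(G,F)$, but we have not determined the exact degree.

\end{document}
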